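\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\title{A short proof of termination for klt pairs with big boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{termination of flips, extremal ray, small birational model}
\subjclass[2020]{14E30}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

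\begin{document}

\begin{abstract}
Hashizume proved that the minimal model programs starting from a projective klt pair $(X,\Delta)$ with $\Delta$ or $K_X+\Delta$ big all terminate, in a bounded number of steps. We give a short proof. The main new point is an explicit bound for the numerical classes of extremal rays, obtained by counting jets on a cone over the contraction. No local volumes, bounds on Cartier indices, finiteness of minimal models or canonical bundle formula are needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\C$. We give a new proof of the following theorem of Hashizume \cite[Theorems 1.1 and 1.2]{Has}.

\begin{thm}[Full termination]\label{main}
Let $(X,\Delta)$ be a projective klt pair, and assume that $\Delta$ or $K_X+\Delta$ is big. There is an integer $N$, depending only on $(X,\Delta)$, such that every $(K_X+\Delta)$-MMP terminates after at most $N$ steps. Moreover, these programs produce only finitely many marked models and marked Mori fiber spaces.
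\end{thm}

Here $\Delta$ is an $\R$-divisor, $X$ need not be $\Q$-factorial, and $K_X+\Delta$ need not be pseudo-effective.

\subsection{Comparison with earlier proofs}
For the MMP with scaling, termination in this setting is due to Birkar--Cascini--Hacon--M\textsuperscript{c}Kernan \cite{BCHM}. Han--Qi--Zhuang \cite{HQZ} bounded the Cartier indices along an arbitrary MMP. Their bound rests on the theory of local volumes, in particular on the finite degree formula of Xu--Zhuang \cite{XZ}. Han--Liu--Zhuang \cite{HLZ} deduced termination results in dimension at most five, and Hashizume \cite{Has} settled all dimensions. Hu--Huang \cite{HH} adapted his argument to the relative case, again with a bound on Cartier indices, and applied it to lc pairs.

The proof in \cite{Has} combines the index bound with the length of extremal rays, uniform rational polytopes, Birkar's lower bound for lc thresholds, the canonical bundle formula and the finiteness of minimal models. We invoke none of these. From \cite{BCHM} we take the existence of flips and of small $\Q$-factorializations. Our other tools are textbook results: the cone theorem, the negativity lemma, klt inversion of adjunction, Kawamata--Viehweg vanishing and duality.

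\subsection{Strategy of the proof}
Like Hashizume, we deduce Theorem \ref{main} from a finiteness theorem for small birational models. The following is a variant of \cite[Theorem 1.3]{Has}.

\begin{thm}\label{finite}
Let $X$ be a normal projective $\Q$-factorial variety and $L\in N^1(X)$ a big class. Let $\F(X,L)$ be the set of small $\Q$-factorial projective models $Y$ of $X$ such that $(Y,G)$ is klt for every effective $\Q$-divisor $G$ with $L-G$ big. Then $\F(X,L)$ is finite.
\end{thm}

This set is closed under $(K+L)$-flips almost by definition. Let $Y$ be a member, $n=\dim X$, and $\Gamma$ a curve spanning a $(K_Y+L)$-negative extremal ray. Our key estimate (Theorem \ref{key}) is
\[
|M\cdot\Gamma|\,\vol(M)\le (n+1)^{n+1}\,(A\cdot\Gamma).
\]
Here $M$ is an ample $\Q$-divisor on $X$ with $L-M$ big, and $A$ is \emph{any} integral Weil divisor with $A\cdot\Gamma>0$. The Cartier index of $A$ does not appear. It follows at once that the rays have only finitely many numerical types. An induction on the Picard number, which treats divisorial and fiber type contractions together, then proves Theorem \ref{finite}.

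Several ideas are borrowed. From \cite{Has} come the view of extremal rays as functions on a fixed N\'eron--Severi space, the passage to the bases of contractions, and the recovery of a model by reversing an MMP with scaling. The idea of following the singularities of a whole linear system through the MMP is from \cite{HQZ}. Our count of jets is related to Fujita's volume bound \cite{Fjt} and to the specialization argument by which Liu--Xu \cite{LX} bound local volumes from above. Sources for individual lemmas are given where they occur.

\subsection{Organization of the paper}
Section \ref{sec-pre} fixes notation and states the results we quote. Section \ref{sec-ray} contains the key estimate, and Section \ref{sec-base} treats contractions that are not small. The two theorems above are proved in Section \ref{sec-main}.

\section{Preliminaries}\label{sec-pre}

\subsection{Definitions}
We follow \cite{KM} for singularities of pairs, and $N^1(X)$ denotes the real N\'eron--Severi space. An $\R$-divisor is \emph{big} if it is $\R$-linearly equivalent to the sum of an ample $\Q$-divisor and an effective $\R$-divisor. Birational contractions preserve bigness.

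\begin{defn}[Steps of an MMP]
As in \cite{Has}, a \emph{step} of a $(K_X+\Delta)$-MMP is a diagram $X\to Z\leftarrow X'$ of birational morphisms of normal projective varieties with the following properties: $\rho(X/Z)=1$, the morphism $X'\to Z$ is small, and $-(K_X+\Delta)$ and $K_{X'}+\Delta'$ are ample over $Z$. Here $\Delta'$ is the pushforward of $\Delta$. A model is \emph{marked} if it is considered together with the birational map from $X$.
\end{defn}

\begin{defn}[Small models]
Let $X$ be normal, projective and $\Q$-factorial. A \emph{small model} of $X$ is a normal projective $\Q$-factorial variety $Y$ with a birational map $X\dashrightarrow Y$ that is an isomorphism in codimension one. We identify small models that are isomorphic compatibly with these maps.
\end{defn}

All small models of $X$ have the same function field, divisors, spaces of sections and canonical divisor $K$. By the negativity lemma they also share $N^1$ and the big cone. A small model is the Proj of the section ring of any of its ample Cartier divisors. Hence \emph{two small models with a common ample class are equal}.

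\begin{defn}
Let $L\in N^1(X)$ be big. We write $G\prec L$ if $G$ is an effective $\Q$-divisor and $L-G$ is big. Thus $\F(X,L)$ consists of the small models $Y$ such that $(Y,G)$ is klt for all $G\prec L$. A \emph{negative ray} of such a $Y$ is an extremal ray of $\NE(Y)$ on which $K+L$ is negative.
\end{defn}

\subsection{Known and basic results}

\begin{thm}\label{mmp}
Let $(Y,B)$ be a projective klt pair.
\begin{enumerate}
\item If $A$ is an ample $\Q$-divisor, then $\NE(Y)$ is the sum of $\NE(Y)_{K_Y+B+A\ge0}$ and finitely many extremal rays spanned by curves.
\item Every $(K_Y+B)$-negative extremal ray $R$ is spanned by a curve and has a contraction $f\colon Y\to Z$. A line bundle of degree zero on $R$ is pulled back from $Z$. If $Y$ is $\Q$-factorial and $f$ is not small (that is, $f$ is divisorial or of fiber type), then $Z$ is $\Q$-factorial.
\item If $Y$ is $\Q$-factorial and $f$ is small, then the flip $Y^+\to Z$ exists. The variety $Y^+$ is a small model of $Y$, and every divisor negative on $R$ becomes ample over $Z$ on $Y^+$. In particular $Y^+$ depends only on $R$. The pair $(Y^+,B)$ is klt.
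\item There is a small projective birational morphism to $Y$ from a normal $\Q$-factorial variety.
\end{enumerate}
\end{thm}

For (1) and (2) see \cite[Theorem 3.7 and Corollary 3.18]{KM}, and \cite[Theorem 1.1]{Fuj11} for real boundaries. For (3) and (4) see \cite[Corollaries 1.4.1 and 1.4.3]{BCHM} and \cite[3.37, 3.38]{KM}.

\begin{thm}[Inversion of adjunction, {\cite[Theorem 5.50]{KM}}]\label{ioa}
Let $(T,B)$ be a pair with $B$ an effective $\Q$-divisor, and let $T_1\not\subset\operatorname{Supp}B$ be a normal prime Cartier divisor. If $(T_1,B|_{T_1})$ is klt at a point, then so is $(T,B)$.
\end{thm}

\begin{thm}[Vanishing, {\cite[Theorem 1-2-3]{KMM}}]\label{kv}
Let $q\colon T\to Z$ be a projective morphism with $T$ smooth. If $Q$ is a $q$-nef and $q$-big $\Q$-divisor with simple normal crossing support, then $R^iq_*\cO_T(K_T+\lceil Q\rceil)=0$ for $i>0$.
\end{thm}

The next lemma is the well-known positivity of the $\alpha$-invariant.

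\begin{lem}\label{alpha}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair and $\Theta\in N^1(X)$. If $\lambda>0$ is small enough, then $(X,\Delta+G)$ is klt for every effective $\R$-divisor $G\equiv\lambda\Theta$.
\end{lem}

\begin{proof}
On a log resolution $\mu\colon X'\to X$ write $K_{X'}+\Delta'=\mu^*(K_X+\Delta)$. Then $\Delta'\le(1-\delta)F$ for some $\delta\in(0,1)$ and some reduced simple normal crossing divisor $F$. Fix a very ample divisor $H$ on $X'$. The multiplicity of $\mu^*G$ at any point is at most $\lambda\,\mu^*\Theta\cdot H^{\dim X-1}$, which is less than $\delta$ for small $\lambda$. Then $(X',\delta^{-1}\mu^*G)$ is klt \cite[Proposition 9.5.13]{Laz}. As $(X',F)$ is lc, the convex combination $(X',(1-\delta)F+\mu^*G)$ is klt.
\end{proof}

\begin{lem}\label{basic}
Let $R$ be a negative ray of $Y\in\F(X,L)$. For every $G\prec L$ there is a $\Q$-divisor $B\ge G$ such that $(Y,B)$ is klt and $(K+B)\cdot R<0$. In particular $R$ can be contracted. If the contraction is small, then $Y^+\in\F(X,L)$.
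\end{lem}

\begin{proof}
The classes $E$ such that $E$ and $L-G-E$ are both big form an open set with $L-G$ in its closure. Take an effective $\Q$-divisor $E$ in this set, close to $L-G$, and put $B=G+E$. Then $B\prec L$ and $(K+B)\cdot R<0$. In the small case $(Y^+,B)$ is klt by Theorem \ref{mmp}(3), hence so is $(Y^+,G)$.
\end{proof}

\section{A bound for extremal rays}\label{sec-ray}

We first bound the dimension of a space of functions on a $\Gm$-variety in terms of the singularities of its homogeneous elements alone.

\begin{lem}\label{jets}
Let $C$ be an affine klt variety of dimension $d$ with a $\Gm$-action that has a fixed point. Let $W\subset\cO(C)$ be a finite-dimensional graded subspace and $k$ a positive integer. If $(C,\frac1k\dv w)$ is klt for every nonzero homogeneous $w\in W$, then
\[
\dim W\le\binom{dk+d-1}{d}.
\]
\end{lem}

\begin{proof}
Let $\PP(W)$ be the space of lines in $W$, and put
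\[
\Sigma=\{(c,[w])\in C\times\PP(W)\mid (C,\tfrac1k\dv w)\text{ is not klt at }c\}.
\]
This set is closed, by the semicontinuity of lc thresholds. We recall the standard proof, which shows by Noetherian induction that $\Sigma_T=\Sigma\cap(C\times T)$ is closed for every closed $T\subset\PP(W)$. We may assume that $T$ is irreducible. Let $T'\to T$ be a resolution and $\mathcal D$ the universal divisor on $C\times T'$. The image $\Sigma'\subset C\times T$ of the non-klt locus of $(C\times T',\frac1k\mathcal D)$ is closed. Cutting $T'$ locally down to a point by smooth hypersurfaces and applying Theorem \ref{ioa} gives $\Sigma'\subset\Sigma_T$. By generic smoothness on a log resolution, equality holds over a dense open $T^\circ\subset T$. So $\Sigma_T=\Sigma'\cup\Sigma_{T\setminus T^\circ}$ is closed.

Let $o\in C$ be a fixed point. The fiber of $\Sigma$ over $o$ is a closed $\Gm$-invariant subset of $\PP(W)$. By hypothesis it contains no fixed point, so it is empty. The image of $\Sigma$ in $C$ is therefore a proper closed subset. Choose a smooth point $c$ outside it. Every nonzero $w\in W$ has multiplicity less than $dk$ at $c$, as one sees by blowing up $c$. Thus $W$ injects into $\cO_{C,c}/\mathfrak m_c^{dk}$.
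\end{proof}

We apply this to the cone that presents a flip as a variation of GIT quotients, a construction of Reid and Thaddeus (see \cite{Tha}).

\begin{setup}\label{setup}
Let $(Y,B)$ be a projective $\Q$-factorial klt pair of dimension $n$ with $B$ a $\Q$-divisor. Let $f\colon Y\to Z$ be the contraction of a $(K_Y+B)$-negative extremal ray, spanned by a curve $\Gamma$. Fix an integral Weil divisor $A$ with $A\cdot\Gamma>0$ and an affine open neighborhood $U$ of the point $f(\Gamma)$. Put $V=f^{-1}(U)$ and
\[
S=\bigoplus_{k\in\mathbb Z}H^0(V,kA)\,t^k\subset\C(Y)[t,t^{-1}],\qquad C=\operatorname{Spec}S.
\]
The grading gives a $\Gm$-action on $C$. Note that $C$ does not depend on $B$.

The ring $S$ is finitely generated. It suffices to check this for Veronese subrings of $S_{\ge0}$ and $S_{\le0}$. For $S_{\ge0}$ it holds because $A$ is $f$-ample. If $f$ is of fiber type, then $S_{\le 0}=S_0=\cO(U)$. If $f$ is divisorial, a positive multiple of $-A$ is the pullback of a Cartier divisor plus an effective exceptional divisor. If $f$ is small, then $-A$ is ample over $Z$ on the flip. In each case the claim follows.

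Let $\pi\colon C^\circ\to V_{\rm sm}$ be the $\Gm$-bundle over the smooth locus given by $\bigoplus_k\cO(kA)t^k$. Then $\cO(C^\circ)=S$, and $C^\circ$ is quasi-affine because $A|_V$ is ample. So $C$ is a normal variety of dimension $n+1$ containing $C^\circ$ as an open subset. The complement has codimension at least two, since $C$ is affine and has the same regular functions as $C^\circ$. For a $\Q$-divisor $G$ on $Y$, let $G_C$ be the closure of $\pi^*G$. In a local trivialization of $\pi$, the function $t$ is the fiber coordinate times an equation of $A$. Hence
\[
\dv(\varphi t^k)=(\dv\varphi+kA)_C,\qquad \dv\bigl(\omega\otimes(dt/t)^{\otimes r}\bigr)=(\dv\omega)_C
\]
for nonzero rational functions $\varphi$ and rational $r$-canonical forms $\omega$ on $Y$. In particular $K_C=(K_Y)_C$. Every $G$ is $\Q$-linearly equivalent to a multiple of $A$ plus the pullback of a $\Q$-Cartier divisor on $Z$. So every $G_C$ is $\Q$-Cartier.
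\end{setup}

The second assertion below is a relative form of the known fact that Cox rings of log Fano varieties are klt (cf.~\cite{GOST}).

\begin{lem}\label{cone}
In Setup \ref{setup}, the action on $C$ has a fixed point, and $(C,B_C)$ is klt.
\end{lem}

\begin{proof}
For $k>0$, an effective divisor on $V$ linearly equivalent to $-kA$ contains $\Gamma$. So $S_kS_{-k}$ lies in the maximal ideal $\mathfrak m\subset S_0$ of $f(\Gamma)$. Therefore $\mathfrak m\oplus\bigoplus_{k\ne0}S_k$ is an ideal, and it defines a fixed point.

The proper closed subset $\operatorname{Sing}C\cup\operatorname{Supp}B_C$ is invariant. So some nonzero homogeneous function vanishes on it. The divisor of this function is $F_C$ for an effective divisor $F$ on $Y$. For small rational $\delta>0$, the pair $(V,B+\delta F)$ is klt and $-(K_V+B+\delta F)$ is ample. By Bertini's theorem there is a klt pair $(V,\Xi)$ with $\Xi\ge B+\delta F$ and $K_V+\Xi\sim_\Q0$.

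Choose a rational $r$-canonical form $\omega$ with divisor $-r\Xi$ on $V$, and put $\Omega=\omega\otimes(dt/t)^{\otimes r}$. In each of the two birational pairs
\[
(C,\Xi_C)\qquad\text{and}\qquad (V\times\PP^1,\ \Xi\times\PP^1+V\times\{0,\infty\})
\]
the boundary is $-\frac1r\dv\Omega$. Every prime divisor $E$ over $C$ has a center on $U$, hence on $V\times\PP^1$ by properness. Its discrepancy is $\frac1r\ord_E\Omega$ for both pairs. The second pair is lc, so the first is lc, and so is $(C,B_C+\delta F_C)$. Outside $\operatorname{Supp}F_C$, the variety $C$ is smooth and $B_C=0$. Thus $(C,B_C)$ is klt.
\end{proof}

\begin{thm}\label{key}
Let $\Gamma$ be a curve spanning a negative ray of $Y\in\F(X,L)$, and let $n=\dim X$. Let $A$ be an integral Weil divisor with $A\cdot\Gamma>0$, and let $M\prec L$ be ample on $X$. Then
\[
|M\cdot\Gamma|\,\vol(M)\le(n+1)^{n+1}\,(A\cdot\Gamma).
\]
\end{thm}

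\begin{proof}
Put $a=(M\cdot\Gamma)/(A\cdot\Gamma)$. We may assume $a\neq0$. By Lemma \ref{basic} we are in Setup \ref{setup}. Since $M-aA$ is trivial on $\Gamma$, we can take $U$ so small that $M\sim_\Q aA$ on $V$. Choose $r>0$ such that $rM$ is Cartier on $X$, the number $e=ra$ is an integer, and $rM\sim eA$ on $V$. Then some $x\in S_e$ has divisor $rM_C$. As $A|_V$ is ample, $S_b\ne0$ for all $b\gg0$. Fix such a $b$ coprime to $e$ and a nonzero $y\in S_b$. Write $\dv y=E_C$ with $E\ge0$ on $Y$.

For $m>0$ consider
\[
W_m=\bigoplus_{i=0}^{m}\ \bigoplus_{j=0}^{|e|-1}H^0(X,irM)\,x^iy^j\ \subset S.
\]
The summands have pairwise distinct degrees $ie+jb$. Hence a nonzero homogeneous $w\in W_m$ lies in a single summand, and $\dv w=G_C$ with $0\le G\sim irM+jE$ on $Y$. If $m$ is so large that $L-M-\frac{|e|}{rm}E$ is big, then $\frac1{rm}G\prec L$. By Lemmas \ref{basic} and \ref{cone}, the pair $(C,\frac1{rm}\dv w)$ is klt. Lemma \ref{jets}, with $d=n+1$ and $k=rm$, now gives
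\[
\dim W_m\le (n+1)^{n+1}\frac{(rm)^{n+1}}{(n+1)!}+O(m^n).
\]
On the other hand, Riemann--Roch on $X$ gives
\[
\dim W_m=|e|\sum_{i=0}^m h^0(X,irM)=|a|\vol(M)\frac{(rm)^{n+1}}{(n+1)!}+O(m^n).
\]
Letting $m\to\infty$ proves the theorem.
\end{proof}

\begin{defn}[cf.~\cite{Has}]
A negative ray $R$ of $Y\in\F(X,L)$ is a ray in the dual space of $N^1(X)$. Its \emph{extremal-ray function} is the element $\zeta\in R$ with $\zeta(K+L)=-1$. Let $\cS(X,L)$ be the set of these functions, for all $Y$ and $R$.
\end{defn}

\begin{cor}\label{rays}
The set $\cS(X,L)$ is finite.
\end{cor}

\begin{proof}
Fix effective ample Cartier divisors $M_1,\dots,M_\rho$ on $X$ forming a basis of $N^1(X)$, and a rational $\epsilon>0$ with $\epsilon M_i\prec L$ for all $i$. A negative ray is spanned by a curve, so it has a generator $\gamma$ such that the $M_i\cdot\gamma$ are integers with greatest common divisor $1$. Some integral combination $A$ of the $M_i$ has $A\cdot\gamma=1$. Theorem \ref{key} with $M=\epsilon M_i$ gives $|M_i\cdot\gamma|\le((n+1)/\epsilon)^{n+1}$. This leaves finitely many possibilities for $\gamma$.
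\end{proof}

\section{Bases of non-small contractions}\label{sec-base}

The following known fact is usually derived from the canonical bundle formula (cf.~\cite{Fuj99}). We prove it directly, in the manner of Kov\'acs's criterion for rational singularities \cite{Kov}.

\begin{lem}\label{descent}
Let $f\colon Y\to Z$ be a contraction of normal projective varieties with $Z$ $\Q$-factorial. Let $B$ and $G$ be effective $\Q$-divisors on $Y$ and $Z$ with $B\ge f^*G$. If $(Y,B)$ is klt and $-(K_Y+B)$ is $f$-ample, then $(Z,G)$ is klt.
\end{lem}

\begin{proof}
Let $g\colon Z'\to Z$ be a log resolution of $(Z,G)$. Take a resolution $h\colon Y'\to Y$ such that $q=fh$ factors as $gf'$ and
\[
Q=q^*(K_Z+G)-h^*(K_Y+B)
\]
has simple normal crossing support. We choose canonical divisors with $g_*K_{Z'}=K_Z$ and $h_*K_{Y'}=K_Y$. Put
\[
F=\lfloor g^*(K_Z+G)\rfloor,\qquad E=K_{Y'}+\lceil Q\rceil .
\]
We must show that $F\le K_{Z'}$.

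Since $(Y,B)$ is klt, we have $E-f'^*F\ge\lceil K_{Y'}-h^*(K_Y+B)\rceil\ge0$. By Theorem \ref{kv}, $R^iq_*\cO(E)=0$ for $i>0$. Over the smooth locus of $Z$ we have $h_*E=f^*K_Z+\lceil f^*G-B\rceil\le f^*K_Z$. As $\cO(K_Z)$ is reflexive, this gives $q_*\cO(E)\subset\cO(K_Z)$. We obtain morphisms
\[
Rg_*\cO(F)\to Rq_*\cO(E)=q_*\cO(E)\hookrightarrow\cO(K_Z)\to\omega_Z^\bullet[-\dim Z],
\]
where $\omega_Z^\bullet$ is the dualizing complex. By Grothendieck duality for $g$, the composite corresponds to a homomorphism $\cO(F)\to\cO(K_{Z'})$. At the generic point this is the identity of $\C(Z)$. Hence $F\le K_{Z'}$.
\end{proof}

For fiber type contractions, the next lemma corresponds to \cite[Theorem 3.5]{Has}.

\begin{lem}\label{bases}
Let $f\colon Y\to Z$ and $f'\colon Y'\to Z'$ be non-small contractions of negative rays of $Y,Y'\in\F(X,L)$ with the same extremal-ray function $\zeta$. Then $Z'$ is a small model of $Z$, in such a way that $f^*=f'^*$ on divisors.
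\end{lem}

\begin{proof}
Both $Z$ and $Z'$ are $\Q$-factorial. Let $\mathcal E$ be the set of effective $\Q$-divisors $G$ on $X$ with $\zeta(G)=0$. By Theorem \ref{mmp}(2) and $f_*\cO_Y=\cO_Z$, the map $f^*$ is a bijection from the effective $\Q$-divisors on $Z$ onto $\mathcal E$. It follows that a nonzero $\varphi\in\C(X)$ lies in $\C(Z)$ if and only if $\dv\varphi+G\ge0$ for some $G\in\mathcal E$. The same statements hold for $f'$.

Thus $\C(Z)=\C(Z')$, and $\theta=(f'^*)^{-1}f^*$ is a linear isomorphism between the spaces of $\Q$-divisors on $Z$ and $Z'$. It identifies the cones of effective divisors and sends $\dv_Z\varphi$ to $\dv_{Z'}\varphi$. The extremal rays of these cones are spanned by the prime divisors. So there is a bijection $P\mapsto P'$ of prime divisors with $\theta(P)=c_PP'$ and $c_P>0$. Then $\ord_{P'}=c_P\ord_P$ on $\C(Z)$, which forces $c_P=1$. Hence $Z\dashrightarrow Z'$ is an isomorphism in codimension one, and $\theta$ is the strict transform.
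\end{proof}

\section{Proofs of the main results}\label{sec-main}

\begin{proof}[Proof of Theorem \ref{finite}]
We use induction on $\rho(X)$. If $\rho(X)\le1$, then $X$ is its only small model. Assume $\rho(X)\ge2$.

Replacing $L$ by a big class $L'$ with $L-L'$ big can only enlarge $\F(X,L)$. So we may assume that $D=K+L$ lies on no rational hyperplane of $N^1(X)$. Then $D$ has nonzero degree on every curve of every small model. Write $\F=\F(X,L)$ and $\cS=\cS(X,L)$. The set $\cS$ is finite by Corollary \ref{rays}. Let $\F_0\subset\F$ consist of the models on which $D$ is ample or which have a negative ray with non-small contraction.

\medskip\noindent\textbf{Step 1.} \emph{The set $\F_0$ is finite.}

The class $D$ is ample on at most one model. It therefore suffices to fix $\zeta\in\cS$ and count the $Y'\in\F$ with a non-small contraction $f'\colon Y'\to Z'$ whose function is $\zeta$. Fix one of them, $f\colon Y\to Z$, and an ample class $L_Z$ on $Z$ with $L-f^*L_Z$ big.

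By Lemma \ref{bases}, each $Z'$ is a small model of $Z$. If $G\prec L_Z$, then $f'^*G=f^*G\prec L$, so $(Z',G)$ is klt by Lemmas \ref{basic} and \ref{descent}. Thus $Z'\in\F(Z,L_Z)$. This set is finite by induction, as $\rho(Z)=\rho(X)-1$. Finally, $Z'$ determines $Y'$: if $H$ is ample on $Z'$, then $f^*H-\delta D$ is ample on $Y'$ for all small $\delta>0$.

\medskip\noindent\textbf{Step 2.} For $Y\in\F$ put
\[
\ell(Y)=\min_{H\text{ ample on }Y}\#\{\zeta\in\cS\mid\zeta(H)\ge0\}.
\]
\emph{Every $Y\in\F\setminus\F_0$ has a flip $Y^+\in\F$ with $\ell(Y^+)<\ell(Y)$.}

Since $L$ is big, there are an effective $\Q$-divisor $B$ and an ample $\Q$-divisor $A$ on $Y$ such that $L-B-A$ is ample on $Y$. Then $B\prec L$, and Theorem \ref{mmp}(1) gives
\[
\NE(Y)=P+\R_{\ge0}\zeta_1+\dots+\R_{\ge0}\zeta_k.
\]
Here $P$ is a closed convex cone with $D>0$ on $P\setminus\{0\}$, and the $\zeta_j\in\cS$ span the distinct negative rays of $Y$. We have $k\ge1$ because $D$ is not ample.

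Choose an ample class $H$ computing $\ell(Y)$. Nearby classes also compute it, so we may assume $\tau:=\zeta_1(H)<\zeta_j(H)$ for all $j\ge2$. The contraction $f\colon Y\to Z$ of $\zeta_1$ is small, and its flip $Y^+$ lies in $\F$ by Lemma \ref{basic}.

The class $H+\tau D$ lies in $\ker\zeta_1=f^*N^1(Z)$. It is positive on $P\setminus\{0\}$ and on $\zeta_2,\dots,\zeta_k$. So all nearby classes in $f^*N^1(Z)$ are nef, and $H+\tau D$ is the pullback of an ample class on $Z$. Hence $H^+=H+(\tau+\delta)D$ is ample on $Y^+$ for small $\delta>0$. We have $\zeta(H^+)<\zeta(H)$ for all $\zeta\in\cS$, and $\zeta_1(H^+)<0<\zeta_1(H)$. Thus $\ell(Y^+)<\ell(Y)$.

\medskip\noindent\textbf{Step 3.} \emph{The set $\F$ is finite.}

In Step 2, the pair $(Y^+,\zeta_1)$ determines $Y$. Indeed, $\operatorname{Nef}(Y^+)\cap\ker\zeta_1$ is the pullback of $\operatorname{Nef}(Z)$. If $H'$ lies in its relative interior, then $H'-\delta D$ is ample on $Y$ for all small $\delta>0$. So the numbers $n_i=\#\{Y\in\F\mid\ell(Y)\le i\}$ satisfy
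\[
n_{-1}=0,\qquad n_i\le\#\F_0+\#\cS\cdot n_{i-1}.
\]
Since $\ell(Y)\le\#\cS$ for all $Y$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<\lambda<1$. If $\Delta$ is big, put $\Theta=\Delta$ and $\Delta_\lambda=(1-\lambda)\Delta$. Otherwise put $\Theta=K_X+\Delta$ and $\Delta_\lambda=\Delta$. We use the same letters for pushforwards by birational contractions. In both cases $\Theta$ is big and
\[
K+\Delta_\lambda+\lambda\Theta=c(K+\Delta)\qquad\text{for some }c\in\{1,1+\lambda\}.
\]

\medskip\noindent\textbf{Step 1.} \emph{There is no infinite sequence of steps $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$.}

Suppose there is one. By the negativity lemma \cite[Lemmas 3.38 and 3.39]{KM}, each step decreases no discrepancy and increases at least one. In particular the pairs $(X_i,\Delta)$ are klt. Take small $\Q$-factorializations $Y_i\to X_i$; these do not change discrepancies. The maps $Y_i\dashrightarrow Y_{i+1}$ are birational contractions. So $\rho(Y_i)$ never increases, and it drops whenever a divisor is contracted. After discarding finitely many terms, all the $Y_i$ are small models of $Y_0$. They are pairwise distinct, because their discrepancies differ.

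Choose $\lambda$ by Lemma \ref{alpha} for $(Y_0,\Delta)$ and $\Theta$. Given $G\prec\lambda\Theta$, take an $\R$-divisor $G'\ge G$ with $G'\sim_\R\lambda\Theta$, and put $B=\Delta_\lambda+G'$. Then $(Y_0,B)$ is klt and $K+B\sim_\R c(K+\Delta)$. So every prime divisor $E$ over $Y_0$ satisfies
\[
a(E,Y_i,B)-a(E,Y_0,B)=c\bigl(a(E,Y_i,\Delta)-a(E,Y_0,\Delta)\bigr)\ge0.
\]
Hence $(Y_i,B)$ is klt, and so is $(Y_i,G)$. Thus every $Y_i$ lies in $\F(Y_0,\lambda\Theta)$, which contradicts Theorem \ref{finite}.

\medskip\noindent\textbf{Step 2.} \emph{There are only finitely many sequences of steps.}

Let $X'$ be reached from $X$ by finitely many steps. On $X'$ write $\Theta\sim_\R A+E$ with $A$ an ample $\Q$-divisor and $E\ge0$. For small rational $\lambda$, the pair $(X',\Delta_\lambda+\lambda E)$ is klt and
\[
c(K_{X'}+\Delta)\sim_\R K_{X'}+(\Delta_\lambda+\lambda E)+\lambda A.
\]
By Theorem \ref{mmp}(1), $X'$ has finitely many $(K_{X'}+\Delta)$-negative extremal rays. A ray determines its contraction $X'\to Z$. In the birational case it also determines the next model, which is the log canonical model of $(X',\Delta)$ over $Z$.

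So the finite sequences of steps from $X$ form a finitely branching tree. By Step 1 this tree has no infinite branch, and by K\"onig's lemma it is finite. Its height bounds the length of every MMP. It gives finitely many marked models, and each of them has finitely many Mori fiber space structures, one at most for each $(K+\Delta)$-negative extremal ray.
\end{proof}

\end{document}
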